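\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Nat}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Hau}{{\mathcal H}}
\newcommand{\Cant}{{\mathcal C}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of the power law for Buffon's needle]{A short proof of the power law for the Buffon needle probability of the four-corner Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\K_n$ be the union of the $4^n$ squares that make up the $n$-th stage of the four-corner Cantor set. Nazarov, Peres and Volberg proved that the average length of the projections of $\K_n$ is $O(n^{\delta-1/6})$ for every $\delta>0$, and Marshall recently replaced $1/6$ by $1/5$. We give a short, self-contained proof that uses no Fourier analysis and yields the stronger bound $O(n^{-1/4}(\log n)^{7/4})$. It combines an entropy estimate, an integration over a square, and two counting arguments.
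\end{abstract}
\maketitle

\section{{\bf Introduction}}

Start from $\K_0=[0,1]^2$, and pass from $\K_n$ to $\K_{n+1}$ by keeping in each square only the four corner squares whose sides are four times shorter. Explicitly,
\[
\K_n=\bigcup_{z\in\Lambda_n}4^{-n}\bigl(3z+[0,1]^2\bigr),\qquad
\Lambda_n=\Bigl\{\sum_{j=0}^{n-1}4^jd_j:\ d_j\in\{0,1\}^2\Bigr\}\subset\Z^2 .
\]
The four-corner Cantor set is $\K=\bigcap_n\K_n$. It equals $\Cant\times\Cant$, where $\Cant$ is the middle-half Cantor set.

The {\bf Favard length} of a compact set $F\subset\R^2$ is
\[
\Fav(F)=\frac1\pi\int_0^\pi\bigl|\{x\cos\theta+y\sin\theta:(x,y)\in F\}\bigr|\,d\theta ,
\]
where $|\cdot|$ is Lebesgue measure. For subsets of the unit square it is proportional to the probability that a random line (Buffon's needle) meets $F$. Besicovitch's projection theorem \cite{Bes} gives $\Fav(\K)=0$, so $\Fav(\K_n)\to0$, and the problem is to find the rate.

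Mattila \cite{Mat} proved the lower bound $c/n$, which Bateman and Volberg \cite{BV} raised to $c\log n/n$. The first explicit upper bound, $C\exp(-c\log_*n)$ with $\log_*$ the iterated logarithm, is due to Peres and Solomyak \cite{PS}. Nazarov, Peres and Volberg \cite{NPV} then showed that, for every $\delta>0$,
\begin{equation}\label{npv}
\Fav(\K_n)\le C_\delta\,n^{\delta-1/6}\qquad\text{for all } n\in\Nat .
\end{equation}
Their method was extended to other sets in \cite{LZ,BLV}, and a streamlined account of its Fourier-analytic half is given in \cite{Laba}. Marshall \cite{Mar} sharpened its combinatorial half and obtained $n^{\delta-1/5}$, the best previous bound known to us. These proofs estimate Riesz products away from their sets of small values, and then convert $L^2$ norms of counting functions into lengths of projections. We prove the following theorem without either step.

\begin{theorem}\label{main}
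There is an absolute constant $C$ such that
\[
\Fav(\K_n)\le C\,n^{-1/4}(\log n)^{7/4}\qquad\text{for all } n\ge2 .
\]
In particular, \eqref{npv} holds for every $\delta>0$.
\end{theorem}

\noindent{\bf Remarks.}
\begin{itemize}
\item No result from the literature is assumed in the proof. It needs no Fourier transform, stopping time or maximal function. The exponent reaches, but does not pass, the value $1/4$ that is singled out in \cite{NPV} as a barrier.
\item Several ideas are borrowed from \cite{NPV}. The identity $\Cant+2\Cant=[0,3]$, on which Claim~\ref{c:free} rests, is the spatial form of their formula for a product of cosines; the role of such tilings is made explicit in \cite{LZ}. Claim~\ref{c:heavy} is a one-scale version of their iteration with green squares. The pigeonholing over scales and the final integration of a distribution function also follow their plan.
\item Claim~\ref{c:flat} is an instance of the principle that a measure of nearly maximal entropy is nearly uniform at most scales; see Hochman and Shmerkin \cite{HS} and Hochman \cite{Hoch}. The second moment bound in its proof is the standard one behind the lower bound $c/n$.
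\item Claim~\ref{c:strip} fixes a point and examines the directions in which other points are seen from it, in the spirit of \cite{Bes}. As far as we know, this claim, Claim~\ref{c:free}, and the way they are combined are new.
\end{itemize}

\medskip

We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$. Put $\pi_t(x,y)=x+ty$ and, for $t\in[0,1]$,
\[
A_n=A_n(t)=\pi_t\bigl(\tfrac13\K_n\bigr)\subset[0,1).
\]
The set $\K_n$ has the symmetries of the square, so only $\theta\in[0,\pi/4]$ matters, and the substitution $t=\tan\theta$ gives
\begin{equation}\label{red}
\Fav(\K_n)\lesssim\int_0^1|A_n(t)|\,dt .
\end{equation}
The sets $A_n$ decrease with $n$, and self-similarity gives
\begin{equation}\label{self}
A_{n+j}=\bigcup_{z\in\Lambda_n}4^{-n}(\pi_tz+A_j).
\end{equation}

We shall compare $\Lambda_n$ with its shifted copies
\[
\Lambda_n^*=\bigl(\Lambda_n+(2,0)\bigr)\cup\bigl(\Lambda_n+(0,2)\bigr).
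\]
The coordinates of points of $\Lambda_n$ are $0$ or $1$ modulo $4$, so $\Lambda_n^*\cap\Lambda_n=\emptyset$. Given parameters $0<\e<1$ and $K\ge1$ and a slope $t\in[0,1]$, call a point $z\in\Lambda_n$
\begin{itemize}
\item \emph{free} if $|\pi_t(w-z)|\ge\e$ for all $w\in\Lambda_n^*$;
\item \emph{heavy} if $|\pi_t(z'-z)|\le5$ for more than $K$ points $z'\in\Lambda_n$.
\end{itemize}
Section~\ref{s:an} shows that, for most slopes and scales, few points are free. Section~\ref{s:comb} shows that a point is seldom neither free nor heavy, and that many heavy points force the projection to be short.

\section{Analytic part.}\label{s:an}

Let $p_n(t)$ be the proportion of free points in $\Lambda_n$. The goal of this section is to find an absolute constant $C_0\ge1$ with the following property. If $N$ is large and
\begin{equation}\label{eps}
\e=C_0\,N^{-1/4}(\log N)^{1/2},
\end{equation}
then there is a set $E\subset[0,1]$ with $|E|\lesssim1/N$ such that
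\begin{equation}\label{goal}
\frac1N\sum_{n=N+1}^{2N}p_n(t)\le\frac13\qquad\text{for all } t\in[0,1]\setminus E .
\end{equation}

Let $d_1,d_2,\dots$ be independent and uniformly distributed on $\{0,1\}^2$, and let $Z=\sum_{j\ge1}4^{-j}d_j$. Denote by $\nu=\nu_t$ the distribution of $\pi_tZ$, a probability measure on $[0,1)$. Let $f_j$ be the probability density that equals $4^j\nu(I)$ on each half-open $4$-adic interval $I$ of length $4^{-j}$. We deduce \eqref{goal} from two claims.

\begin{claim}\label{c:free}
For $t\in[0,1]$, $0<\e<1$ and $1\le k\le n$,
\[
p_n(t)\lesssim\e^{-2}\|f_{n+k}-f_{n-k}\|_1+\e^{-3}4^{-k}.
\]
\end{claim}

\begin{claim}\label{c:flat}
Let $N\ge2$ and $k=\lceil\log_4N\rceil$. For all $t\in[0,1]$ outside a set $E$ with $|E|\lesssim1/N$,
\[
\frac1N\sum_{n=N+1}^{2N}\|f_{n+k}-f_{n-k}\|_1\lesssim\frac{\log N}{\sqrt N}.
\]
\end{claim}

Indeed, for $t\notin E$ the claims bound the left side of \eqref{goal} by an absolute constant times
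\[
\e^{-2}N^{-1/2}\log N+\e^{-3}N^{-1}\le C_0^{-2}+N^{-1/4}.
\]
So \eqref{goal} follows by taking first $C_0$ and then $N$ large.

\begin{proof}[\bf Proof of Claim~\ref{c:free}]
Let $S=\pi_t\Lambda_n^*$. Convolve the indicator of $\{x:\dist(x,S)\ge\e/2\}$ with a standard smooth bump supported in $(-\e/2,\e/2)$. The result is a function $\varphi:\R\to[0,1]$ that vanishes on $S$, equals $1$ at $\pi_tz$ for every free $z$, and satisfies $|\varphi^{(i)}|\lesssim\e^{-i}$ for $i=1,2,3$.

The mixed derivative $\partial_x\partial_y$ of $\Phi=\varphi\circ\pi_t$ is $t\,\varphi''\circ\pi_t$. Hence, for $z\in\Lambda_n$,
\[
t\int_{z+[0,2]^2}\varphi''\circ\pi_t
=\Phi(z)-\Phi\bigl(z+(2,0)\bigr)-\Phi\bigl(z+(0,2)\bigr)+\Phi\bigl(z+(2,2)\bigr).
\]
The two middle terms vanish. The right side is therefore always nonnegative, and it is at least $1$ if $z$ is free. Averaging over $z$, we get
\begin{equation}\label{square}
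p_n(t)\le4t\,\E\,\varphi''\bigl(\pi_t(z+U)\bigr),
\end{equation}
where $z$ and $U$ are independent and uniform on $\Lambda_n$ and $[0,2]^2$, respectively.

We can produce $z+U$ from $4^nZ$ by filling in the missing binary digits. Let $d_0',d_1',\dots$ be further independent uniform elements of $\{0,1\}^2$, and put $Y=d_0'+2\sum_{j\ge1}4^{-j}d_j'$. Then
\[
4^nZ+Y=\sum_{j=1}^n4^{n-j}d_j+\Bigl(d_0'+\sum_{j\ge1}4^{-j}(d_{n+j}+2d_j')\Bigr).
\]
The first sum is uniform on $\Lambda_n$. The bracket is independent of it and uniform on $[0,2]^2$, because each $d_{n+j}+2d_j'$ is uniform on $\{0,1,2,3\}^2$. Conditioning on $Y$ in \eqref{square}, we see that it suffices to bound $\int g\,d\nu$ for $g(x)=\varphi''(4^nx+y)$, uniformly in $y\in\R$. Write
\[
\int g\,d\nu=\Bigl(\int g\,d\nu-\int gf_{n+k}\Bigr)+\int g\,(f_{n+k}-f_{n-k})+\int gf_{n-k}.
\]
The first term is $O(\e^{-3}4^{-k})$, since this bounds the oscillation of $g$ on any interval of length $4^{-n-k}$. The second is $O(\e^{-2}\|f_{n+k}-f_{n-k}\|_1)$. For the third, note that $|\int_Ig|\le2\cdot4^{-n}\|\varphi'\|_\infty$ for every interval $I$. Summing over the $4$-adic intervals of length $4^{k-n}$ gives
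\[
\Bigl|\int gf_{n-k}\Bigr|\le\sum_I4^{n-k}\nu(I)\Bigl|\int_Ig\Bigr|\lesssim\e^{-1}4^{-k}\le\e^{-3}4^{-k}.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Claim~\ref{c:flat}]
We begin with the second moment of $f_j$. If $\widetilde Z$ is an independent copy of $Z$, then
\[
\int f_j^2=4^j\sum_I\nu(I)^2\le4^j\,\Prob\bigl(|\pi_t(Z-\widetilde Z)|\le4^{-j}\bigr).
\]
For $v=(a,b)\ne0$ and $\rho>0$, the set $\{t\in[0,1]:|\pi_tv|\le\rho\}$ has measure at most $4\rho/\|v\|_\infty$. (This is clear if $|b|\ge\|v\|_\infty/2$; otherwise $|\pi_tv|\ge\|v\|_\infty/2$ on $[0,1]$.) With probability $4^{-j}$, the first $j$ digits of $Z$ and $\widetilde Z$ agree. With probability $3\cdot4^{-i}$, the digits first differ in place $i$, and then $\|Z-\widetilde Z\|_\infty\ge\frac23\,4^{-i}$. Therefore
\[
\int_0^1\Bigl(\int f_j^2\Bigr)dt\le4^j\Bigl(4^{-j}+\sum_{i=1}^j3\cdot4^{-i}\cdot6\cdot4^{i-j}\Bigr)=1+18j .
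\]
By Markov's inequality, $E=\{t:\int f_{3N}^2>N^2\}$ has measure $\lesssim1/N$.

Now fix $t\notin E$ and put $H_j=\int f_j\log f_j$. Then $H_0=0$, and Jensen's inequality gives
\[
H_{3N}\le\log\int f_{3N}^2\le2\log N .
\]
If $i\le j$, then $f_i$ is the average of $f_j$ over the $4$-adic intervals of length $4^{-i}$, so $\int f_j\log f_i=H_i$. Using the Cauchy--Schwarz inequality and then $1-u\le\log(1/u)$, we obtain a form of Pinsker's inequality:
\begin{align*}
\tfrac14\|f_j-f_i\|_1^2&\le\int\bigl(\sqrt{f_j}-\sqrt{f_i}\bigr)^2
=2\int_{\{f_j>0\}}f_j\bigl(1-\sqrt{f_i/f_j}\bigr)\\
&\le\int_{\{f_j>0\}}f_j\log(f_j/f_i)=H_j-H_i .
\end{align*}
In particular, $H_j$ is nondecreasing. Since $k\le N$ and each increment $H_{j+1}-H_j$ is counted at most $2k$ times below,
\[
\sum_{n=N+1}^{2N}\|f_{n+k}-f_{n-k}\|_1^2\le4\sum_{n=N+1}^{2N}(H_{n+k}-H_{n-k})\le8kH_{3N}\lesssim(\log N)^2 .
\]
The claim follows by the Cauchy--Schwarz inequality in $n$.
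\end{proof}

\section{Combinatorial part.}\label{s:comb}

Two facts about heavy points remain to be proved. The first concerns one point and all slopes, and the second concerns one slope and all points. In both, $n\ge1$, $0<\e<1$ and $K\ge1$ are arbitrary.

\begin{claim}\label{c:strip}
For each $z\in\Lambda_n$, the set $B$ of slopes $t\in[0,1]$ for which $z$ is neither free nor heavy satisfies $|B|\le10K\e$.
\end{claim}

\begin{claim}\label{c:heavy}
If, for some slope $t$, at least a third of the points of $\Lambda_n$ are heavy, then $|A_{rn}(t)|\le36/K+(2/3)^r$ for all $r\in\Nat$.
\end{claim}

\begin{proof}[\bf Proof of Claim~\ref{c:strip}]
Let $V$ be the set of vectors $v\in\Lambda_n^*-z$ such that $|\pi_{t_v}v|<\e$ for some $t_v\in B$, and fix one such $t_v$ for each $v\in V$. Each $v=(a,b)\in V$ is a nonzero integer vector and $\e<1$, so $b\ne0$. Thus
\[
I_v=\{s\in\R:|\pi_sv|\le1\}
\]
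is an interval of length $2/|b|\le2$. It contains $t_v$, so it lies in $[-2,3]$. Since $z$ is not free for any $t\in B$, the intervals $\{t:|\pi_tv|<\e\}$, $v\in V$, cover $B$. Hence
\[
|B|\le\e\sum_{v\in V}|I_v| ,
\]
and it is enough to show that no point $s$ belongs to more than $2K$ of the intervals $I_v$.

Among the intervals containing $s$, let $I_u$ be a shortest one. If $s\in I_v$ and $v=(a,b)$, then $|t_u-s|\le|I_u|\le|I_v|=2/|b|$, and so
\[
|\pi_{t_u}v|\le|\pi_sv|+|t_u-s|\,|b|\le3 .
\]
Write $v=z'+e-z$ with $z'\in\Lambda_n$ and $e\in\{(2,0),(0,2)\}$. Then $|\pi_{t_u}(z'-z)|\le5$. As $z$ is not heavy for the slope $t_u$, there are at most $K$ choices for $z'$, and hence at most $2K$ choices for $v$.
\end{proof}

\begin{proof}[\bf Proof of Claim~\ref{c:heavy}]
The function $x\mapsto\#\{z'\in\Lambda_n:|x-\pi_tz'|\le6\}$ has integral $12\cdot4^n$, and it exceeds $K$ on $\pi_tz+[0,1]$ whenever $z$ is heavy. So the union of these unit intervals has measure at most $12\cdot4^n/K$. Apply this to the heavy points in \eqref{self}, and simply add up the contributions of the other points. This gives
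\[
|A_{n+j}|\le\frac{12}K+\frac23\,|A_j|\qquad\text{for all } j\ge0 .
\]
Iterate, starting from $|A_0|\le1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Let $N$ be large, and take $\e$ and $E$ as in \eqref{eps} and \eqref{goal}. Put $r=\lceil3\log N\rceil$ and $M=2rN$, so that $(2/3)^r\le1/N\le\e/2$. Fix $\lambda\in[\e,1]$ and set $K=72/\lambda$. Choose $n$ uniformly from $\{N+1,\dots,2N\}$, and then choose $z$ uniformly from $\Lambda_n$.

Suppose that $t\notin E$ and $|A_M(t)|>\lambda$. By \eqref{goal}, the point $z$ is free with probability at most $1/3$. For every $n\le2N$ we have
\[
|A_{rn}(t)|\ge|A_M(t)|>\lambda\ge36/K+(2/3)^r,
\]
so by Claim~\ref{c:heavy} the point $z$ is heavy with probability less than $1/3$. Thus $z$ is neither free nor heavy with probability at least $1/3$. By Claim~\ref{c:strip} and Fubini's theorem, the set of such $t$ has measure at most $30K\e$. Adding $|E|\lesssim1/N$, we arrive at the weak type estimate
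\[
\bigl|\{t\in[0,1]:|A_M(t)|>\lambda\}\bigr|\lesssim\frac\e\lambda,\qquad\e\le\lambda\le1 .
\]
Since $|A_M(t)|\le1$, it follows that
\[
\int_0^1|A_M(t)|\,dt\lesssim\e+\int_\e^1\frac\e\lambda\,d\lambda\lesssim N^{-1/4}(\log N)^{3/2}.
\]
Finally, given a large integer $m$, take $N=\lfloor m/(8\log m)\rfloor$. Then $M\le8N\log N\le m$, so $A_m\subset A_M$ and
\begin{equation}\label{final}
\int_0^1|A_m(t)|\,dt\lesssim m^{-1/4}(\log m)^{7/4}.
\end{equation}
The finitely many remaining $m\ge2$ are absorbed in the constant, and \eqref{red} completes the proof.
\end{proof}

\section{$h$-Hausdorff measures of the projections.}

Let $\Hau_h$ be the Hausdorff measure whose gauge function is $h(s)=s(\log\frac1s)^c$ for small $s$. It is observed in \cite{NPV} that \eqref{npv} makes almost every projection of $\K$ null for $\Hau_h$ when $0<c<1/6$. The same deduction now covers a larger range.

\begin{theorem}
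If $0<c<1/4$, then the projection of $\K$ in almost every direction is $\Hau_h$-null.
\end{theorem}

\begin{proof}
By symmetry and scaling it suffices to consider $\pi_t(\frac13\K)\subset A_n(t)$ for $t\in[0,1]$. The set $A_n(t)$ is a union of intervals of length at least $4^{-n}/3$, so it can be covered by $O(4^n|A_n(t)|)$ intervals of length $4^{-n}$. Hence
\[
\Hau_h\bigl(\pi_t(\tfrac13\K)\bigr)\lesssim\liminf_{n\to\infty}n^c|A_n(t)| .
\]
By \eqref{final} and Fatou's lemma, the right side vanishes for almost every $t$.
\end{proof}

\end{document}
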